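\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Borcherds products and the growth of Fourier coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The exponents of a Borcherds product grow like the exponential of the square root of
a quadratic form. We prove that this is the only algebraic growth law for
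Fourier coefficients or product exponents of meromorphic modular forms on tube domains of
dimension at least two. It occurs only for ${\rm O}(2,n)$, and only in the presence of a Heegner divisor.
In every other case the partial derivatives of the growth rate are algebraically independent,
and the growth rate determines the commensurability class of the modular group.
\end{abstract}

\maketitle

\section{Introduction}

A Borcherds product (\cite{Bo95}, \cite{Bo98}) is a modular form for ${\rm O}(2,n)$
with an expansion $q^{\rho}\prod_{\lambda}(1-q^{\lambda})^{c(\lambda)}$
whose exponents are Fourier coefficients of a weakly holomorphic modular form of one variable.
By the Hardy--Ramanujan--Rademacher formula, $\log|c(\lambda)|$ grows like
the square root of the norm of $\lambda$. This asymptotic behavior is how
the divisor of the product was first located in \cite{Bo95}.
Passing to smaller type IV domains leads to no other behavior:
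Ma \cite{Ma} showed that quasi-pullback preserves the class of Borcherds products,
and computed its effect on the exponents.

At the end of \cite{Bo95}, Borcherds asked whether his method can be used for other semisimple groups.
Every modular form on a tube domain has \textit{some} product expansion (Remark \ref{rmk:existence}),
so the question concerns the nature of the exponents.
In this paper we determine how such exponents can grow, for all tube domains,
and we do the same for the Fourier coefficients of meromorphic modular forms.

Let $\D=V+iC$ be a symmetric tube domain of dimension $n\geq2$.
Let $G$ be a $\Q$-simple adjoint group with $G(\R)^{+}={\rm Aut}(\D)^{0}$,
in which the subgroup of translations and the subgroup of linear maps are defined over $\Q$.
This is the standard picture at a $0$-dimensional cusp, and it gives $V$ a $\Q$-structure $V_{\Q}$.
It covers the orthogonal, Siegel, Hermitian, Hilbert and exceptional modular groups.
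We say that $G$ is of \textit{orthogonal type} if it is the adjoint group of
${\rm SO}(U\oplus V_{\Q})$, where $U$ is the hyperbolic plane and $V_{\Q}$ carries a rational
quadratic form $Q$ of signature $(1,n-1)$ with positive cone $C$.
In that case $Q^{\vee}$ denotes the dual form on $V^{\vee}$,
normalized by $Q^{\vee}(\frac{1}{2}dQ_{v})=Q(v)$.

Let $F$ be a meromorphic modular form for an arithmetic group $\Gamma\subset G(\Q)\cap G(\R)^{+}$,
with polar set $E\subset\D$.
Over each connected component $\Omega$ of $C\setminus\im(E)$ it has a Fourier expansion
\begin{equation*}
F(Z)=\sum_{\lambda}a(\lambda)q^{\lambda},\qquad q^{\lambda}=\exp(2\pi i(\lambda,Z)),
\end{equation*}
where $\lambda$ runs over a lattice in $V^{\vee}$.
We define the \textit{growth function} of the sequence $a(\lambda)$ by
\begin{equation}\label{eqn:growth}
h(\xi)=\limsup_{t\to0^{+},\ t\lambda\to\xi}\ \frac{t}{2\pi}\log|a(\lambda)|,
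\qquad 0\ne\xi\in V^{\vee}.
\end{equation}
It is homogeneous of degree $1$, and $\exp(2\pi h(\lambda))$ is the exponential size of
the coefficients in directions near $\lambda$.
The set $\Omega$ is convex. We call $\xi$ \textit{visible} if it is an inner normal of $\Omega$ at a point of $C$
near which $\partial\Omega$ is real analytic with nonzero Gauss curvature.
Our main result is the following dichotomy.

\begin{theorem}\label{main}
Assume that $F$ is not holomorphic. The visible directions form a nonempty open cone $\Xi$.
The function $h$ is real analytic on $\Xi$, and positive on a nonempty open subcone.
On each connected component of $\Xi$, exactly one of the following holds.
\begin{enumerate}
\item The group $G$ is of orthogonal type, $h=\sqrt{m\,Q^{\vee}}$ for a rational number $m>0$,
and $F$ has a pole along a rational quadratic divisor $Q(Z-X_{0})=-m$ with $X_{0}\in V_{\Q}$.
\item The $n$ derivatives $\partial h/\partial\xi_{1},\dots,\partial h/\partial\xi_{n}$
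are algebraically independent over $\R(\xi_{1},\dots,\xi_{n})$.
\end{enumerate}
If all poles of $F$ are rational quadratic divisors, only {\rm (1)} occurs.
\end{theorem}

In case (2), $h$ is transcendental, and the only algebraic differential equations of first order
that it satisfies are the consequences of Euler's identity.
For product expansions we obtain the following.

\begin{corollary}\label{cor:product}
Let $F=\kappa\,q^{\rho}\prod_{\lambda}(1-q^{\lambda})^{c(\lambda)}$ be a product expansion of
a nonconstant meromorphic modular form. On some nonempty open cone, the growth function $h_{c}$ of the exponents
is positive, real analytic, and satisfies {\rm (1)} or {\rm (2)}, with ``zero or pole'' in place of ``pole''.
In particular, if $\max(h_{c},0)$ is semialgebraic, then $G$ is of orthogonal type and
the support of ${\rm div}(F)$ contains a rational quadratic divisor.
\end{corollary}

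Thus, outside the orthogonal case, Borcherds' question has a negative answer on tube domains
for every construction whose exponents have an algebraic growth rate.
Nothing is assumed about the origin of the exponents, and only the leading term of
$\log|c(\lambda)|$ matters.

The law in case (1) is shared by infinitely many commensurability classes of groups.
Case (2) is rigid.

\begin{theorem}\label{thm:rigid}
Let $F_{1},F_{2}$ be meromorphic modular forms on $\D$ for arithmetic subgroups $\Gamma_{1},\Gamma_{2}$ of
two $\Q$-groups $G_{1},G_{2}$ as above.
Suppose that their growth functions agree on a nonempty open cone which is visible for both,
and on which case {\rm (2)} holds.
Then $G_{1}=G_{2}$, so $\Gamma_{1}$ and $\Gamma_{2}$ are commensurable.
Moreover, there is $b\in V_{\Q}$ such that $F_{2}(Z)$ has a polar component in common with
$F_{1}(Z+b)$ or with $\overline{F_{1}(-\bar{Z}+b)}$.
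\end{theorem}

The closest earlier results are of three kinds.
\begin{itemize}
\item Bruinier (\cite{Br}, \cite{Br14}) characterizes Borcherds products by their divisors,
and Heim and Murase \cite{HM} by multiplicative Hecke symmetries.
These theorems take place on ${\rm O}(2,n)$ and start from exact data rather than asymptotic data.
\item Hardy and Ramanujan \cite{HR} computed the coefficients of meromorphic modular forms
of one variable from their poles. In several variables, asymptotic formulas are known for
reciprocals of Borcherds products, where $2\pi h$ is the entropy of certain black holes (see \cite{BCGK}).
Theorem \ref{main} is a converse to these computations.
\item The relation between convergence domains, amoebas, the logarithmic Gauss map and
the size of coefficients is well known for rational functions on a torus
(\cite{GKZ}, \cite{Mik}, \cite{PPT}, \cite{PW}). We adapt these ideas in \S\ref{sec:convergence}.
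\end{itemize}

The proof has two steps. First we show that, at a general visible direction,
the gradient of $h$ is the imaginary part of the inverse of the Gauss map of $E$.
Then we prove that inverse Gauss maps of non-special divisors are as algebraically independent as they can be
(Proposition \ref{prop:Gauss}). The second step rests on the Ax--Schanuel theorem with derivatives of
Mok, Pila and Tsimerman \cite{MPT}, in the form given in \cite{BCFN} and \cite{BT}.
We apply it to $E$ and its complex conjugate together. A similar doubling was used by
Tamiozzo \cite{Ta} for real algebraic curves in the upper half plane.

Our results concern $h$ as a function; they do not assert the transcendence of any particular value.
We do not treat Fourier--Jacobi expansions at cusps of positive dimension.

\section{Tube domains and special subdomains}\label{sec:prelim}

In this section we fix notation, recall two theorems on functional transcendence,
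and describe the special subdomains of codimension $1$.

\subsection{Tube domains}\label{ssec:tube}

We regard $V$ as a Euclidean Jordan algebra with unit $e$ and symmetric cone $C$ (\cite{FK}).
The group $G(\C)$ acts on the compact dual $\check{\D}$, which contains $V_{\C}$ as a Zariski open set.
Let $N\subset G$ be the group of translations, $L$ the group of linear maps,
and $N^{-}$ the unipotent group opposite to $N$.
The decomposition $\mathfrak{g}=\mathfrak{n}^{-}\oplus\mathfrak{l}\oplus\mathfrak{n}$
is the eigenspace decomposition of the Euler vector field, which belongs to $\mathfrak{l}_{\Q}$.
The space $\mathfrak{n}^{-}_{\Q}$ is the Killing dual of $\mathfrak{n}_{\Q}=V_{\Q}$,
and these two spaces generate $\mathfrak{g}_{\Q}$.
Hence \textit{the $\Q$-structure of $G$ is determined by $V_{\Q}$}.

We shrink $\Gamma$ whenever convenient. In particular we may assume that it is neat,
and that our modular forms are periodic under $\Gamma\cap N$.

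A \textit{modular hypersurface} is a nonempty closed analytic subset $E\subset\D$ of pure codimension $1$
which is invariant under an arithmetic subgroup $\Gamma$.
As $G$ is $\Q$-simple and $n\geq2$, the Baily--Borel boundary of $\Gamma\backslash\D$ has codimension
at least $2$ (\cite{BB}). So $\Gamma\backslash E$ is algebraic by the theorems of Remmert--Stein and Chow.
A \textit{branch} of $E$ is a nonempty connected open subset of its smooth locus.

For $A\subset\D$ we put $A^{\ast}=\{-\bar{Z}\mid Z\in A\}$.
Conjugation by $Z\mapsto-\bar{Z}$ acts by $-1$ on $\mathfrak{n}\oplus\mathfrak{n}^{-}$ and by $1$ on $\mathfrak{l}$,
so it is a $\Q$-automorphism of $G$. Therefore $E^{\ast}$ is a modular hypersurface if $E$ is.

\subsection{Functional transcendence}\label{ssec:AS}

Let $\mathbf{G}=G_{1}\times\cdots\times G_{k}$ be a product of groups as above, acting on $\D^{k}$.
For $z\in\D^{k}$ let $M_{z}\subset\mathbf{G}$ be the Mumford--Tate group, that is,
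the smallest $\Q$-subgroup containing the circle of rotations about $z$.
The orbit $M_{z}(\R)^{+}z$ is called a \textit{special subdomain}.
An orbit $H(\R)^{+}z$, with $H$ a connected semisimple normal $\Q$-subgroup of $M_{z}$,
is called \textit{weakly special}.
These are closed totally geodesic complex submanifolds,
and there are only countably many special subdomains (see \cite{Moo}).

Let $k=1$. If $M_{z}=G$, then $H=1$ or $H=G$.
If $M_{z}\ne G$, then $M_{z}(\R)^{+}z\ne\D$, because the infinitesimal transvections at $z$ generate $\mathfrak{g}_{\R}$.
Hence \textit{a proper weakly special subdomain of $\D$ of positive dimension lies in a proper special subdomain}.
We call a branch \textit{special} if it lies in a proper special subdomain.

\begin{theorem}[Ax--Lindemann, \cite{KUY}]\label{thm:AL}
Let $\ell$ be an irreducible component of the intersection of $\D$ with an algebraic subvariety of $\check{\D}$.
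The Zariski closure of the image of $\ell$ in $\Gamma\backslash\D$ is the image of a weakly special subdomain.
\end{theorem}

For a neat arithmetic subgroup $\mathbf{\Gamma}$ of $\mathbf{G}$, let
\begin{equation*}
P=\mathbf{\Gamma}\backslash(\D^{k}\times\mathbf{G}(\C)),\qquad
\sigma(z)=[z,1],\qquad \beta([z,g])=g^{-1}z.
\end{equation*}
Then $P$ is an algebraic principal $\mathbf{G}(\C)$-bundle over $\mathbf{\Gamma}\backslash\D^{k}$.
Its natural flat connection and the equivariant map $\beta\colon P\to\check{\D}^{k}$ are algebraic
(Chapter III of \cite{Mil}; \S2 of \cite{BT}).
The following is Theorem 1.3 of \cite{BT}, applied to the adjoint variation of Hodge structure.

\begin{theorem}[Ax--Schanuel, \cite{MPT}, \cite{BCFN}, \cite{BT}]\label{thm:AS}
Let $\Sigma\subset\D^{k}$ be a connected, locally closed complex submanifold
which lies in no proper weakly special subdomain.
Then the Zariski closure of $\sigma(\Sigma)$ in $P$ has dimension at least $\dim\Sigma+\dim\mathbf{G}$.
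\end{theorem}

\subsection{Special hypersurfaces}

The next lemma also follows from the classification of totally geodesic hypersurfaces.
We include a direct proof.

\begin{lemma}\label{lem:special}
If $\D$ has a special subdomain $\D'$ of codimension $1$, then $G$ is of orthogonal type and
$\D'$ is a rational quadratic divisor. Thus it has an equation
\begin{equation}\label{eqn:rqd}
(\lambda,Z)=c \qquad\text{or}\qquad Q(Z-X_{0})=-m
\end{equation}
with $\lambda,c,X_{0},m$ rational.
In the second case, if $T_{Z}\D'$ is the complexification of a real hyperplane, then $Q(\im Z)=m$.
\end{lemma}

\begin{proof}
Write $\D'=M_{z}(\R)^{+}z$ and $\mathfrak{m}={\rm Lie}(M_{z})$.
Move $z$ to $ie$ by an element of $G(\R)^{+}$.
The tangent space $T\subset V_{\C}$ of $\D'$ is a Jordan subtriple (\cite{Sa}).
This means that $\mathsf{P}(x)\bar{y}\in T$ for $x,y\in T$, where $\mathsf{P}$ is the quadratic representation.
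Write $T=u^{\perp}$ with respect to $\langle x,y\rangle={\rm tr}(x\bar{y})$.
By the polar decomposition (Chapter X of \cite{FK}), we may assume that $u=\sum u_{j}e_{j}$
for a Jordan frame $e_{1},\dots,e_{r}$ and real numbers $u_{j}\geq0$.
Since $\langle\mathsf{P}(x)\bar{y},u\rangle=\langle\mathsf{P}(x)u,y\rangle$, we have
\begin{equation}\label{eqn:triple}
\mathsf{P}(x)u\in\C u\qquad\text{for all }x\in u^{\perp}.
\end{equation}

Suppose that $u_{j}\ne0$ and $u_{l}=0$. For $x$ in the Peirce space $V_{jl}$ we have
$\mathsf{P}(x)u=\frac{1}{2}u_{j}\langle x,x\rangle e_{l}$, so $V_{jl}=0$ by \eqref{eqn:triple}.
Thus the indices $l$ with $u_{l}=0$ define an ideal of $V$ contained in $T$.
If this ideal were nonzero, $\mathfrak{m}_{\R}$ would contain a nonzero ideal of $\mathfrak{g}_{\R}$.
The largest ideal of $\mathfrak{g}_{\C}$ inside $\mathfrak{m}_{\C}$ is defined over $\Q$,
so we would have $\mathfrak{m}=\mathfrak{g}$. Hence all $u_{j}$ are positive.
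Now take $x=\sum x_{j}e_{j}$ in \eqref{eqn:triple}.
We find that $\sum x_{j}u_{j}=0$ implies $x_{1}^{2}=\cdots=x_{r}^{2}$.
As $n\geq2$, this forces $r=2$ and $u\in\R e$.

The Jordan determinant is then a quadratic form of signature $(1,n-1)$.
Up to scalars it is the only nondegenerate quadratic form which is semi-invariant under $L$,
so it has a rational positive multiple $Q$.
Since $V_{\Q}$ determines the $\Q$-structure, $G$ is of orthogonal type.
The space $T=e^{\perp}$ is tangent to the quadratic divisor $\det Z=-1$.
A totally geodesic submanifold is determined by one tangent space, so the original $\D'$ equals
$x^{\perp}\cap\D$ for a real vector $x$ of negative norm.
It follows that $\mathfrak{m}_{\R}=\mathfrak{so}(x^{\perp})$.
The line $\R x$ is the subspace killed by $\mathfrak{m}$, so it is rational. This gives \eqref{eqn:rqd}.

In the second case, $T_{Z}\D'$ is the kernel of $dQ_{Z-X_{0}}$.
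If it is real, then $Z-X_{0}=(t+i)Y$ with $t\in\R$ and $Y=\im Z$.
The equation $(t+i)^{2}Q(Y)=-m$ gives $t=0$ and $Q(Y)=m$.
\end{proof}

\section{Domains of convergence}\label{sec:convergence}

Let $E$ be a modular hypersurface. Since $E$ is periodic, its \textit{amoeba} $\im(E)$ is closed in $C$.
We fix a connected component $\Omega$ of $C\setminus\im(E)$ and put
\begin{equation*}
B=\partial\Omega\cap C\ \subset\ \im(E).
\end{equation*}
As $\D$ is convex, $E$ is the zero set of a holomorphic function $f$ on $\D$.
Bochner's tube theorem, applied to $1/f$, shows that $\Omega$ is convex.

\subsection{The growth function}\label{ssec:growth}

Let $\varphi=\sum a(\lambda)q^{\lambda}$ be a periodic holomorphic function on $V+i\Omega$.
We say that $\varphi$ is \textit{singular along $E$} if it does not extend holomorphically
to the tube over any larger convex open subset of $C$.
A meromorphic modular form with polar set $E$ has this property.
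We define $h$ by Equation \eqref{eqn:growth}.

\begin{lemma}\label{lem:support}
Assume that $\varphi$ is singular along $E$.
If $B$ is smooth near $Y\in B$, with inner normal $\nu$ at $Y$, then $h(\nu)=(\nu,Y)$.
\end{lemma}

\begin{proof}
For $Y'\in\Omega$ we have $a(\lambda)=O(e^{2\pi(\lambda,Y')})$.
Hence $h(\xi)\leq(\xi,Y')$ for all $\xi\ne0$ and all $Y'\in\overline{\Omega}$.

Suppose that $h(\xi)<(\xi,Y)$ for all $\xi\ne0$. By compactness of the unit sphere, there is $\varepsilon>0$
such that $\log|a(\lambda)|\leq2\pi(\lambda,Y)-\varepsilon|\lambda|$ for all large $\lambda$.
The series then converges over a ball around $Y$, and so over the convex hull of this ball and $\Omega$.
This contradicts the assumption.
Therefore $h(\xi)=(\xi,Y)$ for some $\xi\ne0$.
This $\xi$ attains its minimum on $\overline{\Omega}$ at $Y$, so it is a positive multiple of $\nu$.
\end{proof}

A visible direction $\xi$ attains its minimum on $\overline{\Omega}$ at a unique point $Y(\xi)$.
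By the inverse function theorem, $\Xi$ is open and $Y(\xi)$ is real analytic.
Lemma \ref{lem:support} and the relation $(\xi,dY(\xi))=0$ give
\begin{equation}\label{eqn:gradient}
h(\xi)=(\xi,Y(\xi)),\qquad\nabla h(\xi)=Y(\xi)\qquad(\xi\in\Xi).
\end{equation}

The next lemma will be used to show that visible directions exist.

\begin{lemma}\label{lem:origin}
There is a nonempty open subset of $B$ at each point $Y$ of which every inner normal $\xi$ satisfies $(\xi,Y)>0$.
\end{lemma}

\begin{proof}
We first show that $0\notin\overline{\Omega}$.
Otherwise $t\Omega\subset\Omega$ for $0<t\leq1$ by convexity.
Let $a\in G(\R)^{+}$ be the map $Z\mapsto Z/2$.
Since $\Gamma$ is an irreducible lattice, $a$ acts ergodically on $\Gamma\backslash G(\R)^{+}$
by Moore's theorem \cite{Mo}. So for almost every $g$, the sequence $\Gamma ga^{j}$, $j\geq0$,
visits each nonempty open set infinitely often.
We can choose such a $g$ in the open set of products
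\begin{equation*}
g=u\,l\,v,\qquad u\in N(\R),\quad l\in L(\R)^{+},\quad v\in N^{-}(\R),\quad l(e)\in\Omega.
\end{equation*}
Choose $g_{0}$ with $g_{0}(ie)\in E$.
There are arbitrarily large $j$, and $w$ arbitrarily close to $1$, such that $ga^{j}w\in\Gamma g_{0}$.
Then $ga^{j}w(ie)\in E$. On the other hand, $v_{j}=a^{-j}va^{j}$ tends to $1$, so
\begin{equation*}
\im\bigl(ga^{j}w(ie)\bigr)=2^{-j}\im\bigl(l\,v_{j}w(ie)\bigr)\in2^{-j}\Omega\subset\Omega.
\end{equation*}
This is a contradiction.

Consequently, the segment from $0$ to a point of $\Omega$ meets $B$ at a point $Y_{0}$,
and $sY_{0}\in\Omega$ for some $s>1$.
For $Y\in B$ near $Y_{0}$ we still have $sY\in\Omega$.
An inner normal $\xi$ at $Y$ then satisfies $(\xi,sY)>(\xi,Y)$, that is, $(\xi,Y)>0$.
\end{proof}

\subsection{The boundary}

The \textit{Gauss map} of a branch $A$ is the holomorphic map $A\to\proj(V_{\C}^{\vee})$
sending $Z$ to the hyperplane $T_{Z}A\subset V_{\C}$.

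\begin{proposition}\label{prop:boundary}
Every nonempty open subset of $B$ contains a nonempty open subset $B'$
which is a real analytic hypersurface of one of the following kinds.
\begin{itemize}
\item[(a)] $B'$ lies in a rational linear hyperplane, and $E$ contains a rational quadratic divisor.
\item[(b)] $B'$ lies in a hyperboloid $Q(Y)=m$, and $E$ contains a rational quadratic divisor $Q(Z-X_{0})=-m$.
\item[(c)] $B'$ has nonzero Gauss curvature. There is a non-special branch $A$ of $E$ whose Gauss map has
a holomorphic inverse $Z(\nu)$, and $\im Z(\xi)=Y(\xi)$ for all inner normals $\xi$ of $B'$.
\end{itemize}
In cases {\rm (a)} and {\rm (b)}, $G$ is of orthogonal type.
\end{proposition}

\begin{proof}
We shrink $B'$ several times in the course of the proof.

\textit{Step 1.}
The map $\im\colon E/(\Gamma\cap N)\to C$ is proper and real analytic.
Hence $\im(E)$, $\Omega$ and the topological hypersurface $B$ are subanalytic in $C$.
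By definable choice and analytic cell decomposition for bounded subanalytic sets (\cite{DM}),
we may assume that $B'$ is real analytic and that there is a real analytic map $s\colon B'\to E$ with $\im s(Y)=Y$.
Writing $B'$ as a graph, we find a convex analytic function $r$ on a ball, with $dr\ne0$,
such that $B'=\{r=0\}$ and $\Omega=\{r<0\}$ in this ball. Let
\begin{equation*}
K_{Y}=\{v\in V\mid dr_{Y}(v)=0,\ r''_{Y}(v,v)=0\}
\end{equation*}
be the kernel of the second fundamental form. We may assume that its dimension $d$ is constant.
The fibers of the real Gauss map of $B'$ are then manifolds of dimension $d$.
They are convex, being the intersections of $\overline{\Omega}$ with a supporting hyperplane and the ball.
So the fiber through $Y$ is open in $Y+K_{Y}$.

\textit{Step 2.}
We claim that if $Z\in E$ and $Y=\im Z\in B'$, then
\begin{equation}\label{eqn:ruling}
(Z+K_{Y}\otimes\C)\cap\D\ \subset\ E.
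\end{equation}
Choose $w\in V$ with $dr_{Y}(w)<0$.
For small $\varepsilon>0$, the function $v\mapsto f(Z+v+i\varepsilon w)$ has no zero on a fixed small ball
in $K_{Y}\otimes\C$, because the imaginary part of its argument lies in $\Omega$.
Its limit as $\varepsilon\to0$ vanishes at $v=0$. By Hurwitz's theorem the limit vanishes identically.
This proves \eqref{eqn:ruling}. In particular,
\begin{equation*}
S=\{s(Y)+x\mid Y\in B',\ x\in K_{Y}\}
\end{equation*}
is a real analytic manifold of dimension $n-1+d$ contained in $E$.

\textit{Step 3.}
Stratify $E$ by iterated singular loci. After replacing $S$ by an open subset, and $B'$ by its image,
we may assume that $S$ lies in a small connected complex manifold $A$ which is open in one stratum.
The function $R=r\circ\im$ is nonnegative on $A$, because $\im(A)$ does not meet $\Omega$, and it vanishes on $S$.
Let $Z\in S$ and $Y=\im Z$. Then $dR$ vanishes on the complex space $T_{Z}A$, so
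\begin{equation}\label{eqn:tangent}
T_{Z}A\subset\ker(dr_{Y})\otimes\C.
\end{equation}
Moreover, the Hessian of $R|_{A}$ vanishes on $T_{Z}S$.
Hence the Levi form of $R$ vanishes on every $v\in T_{Z}S\cap iT_{Z}S$. This says that
\begin{equation*}
r''_{Y}(\re v,\re v)+r''_{Y}(\im v,\im v)=0.
\end{equation*}
By the convexity of $r$ and \eqref{eqn:tangent}, we get $v\in K_{Y}\otimes\C$. Therefore
\begin{equation*}
\dim_{\C}(T_{Z}S+iT_{Z}S)=\dim_{\R}S-\dim_{\C}(T_{Z}S\cap iT_{Z}S)\geq n-1.
\end{equation*}
It follows that $A$ is a branch of $E$, that \eqref{eqn:tangent} is an equality,
and that $T_{Z}S$ spans $T_{Z}A$ over $\C$.
Thus no nonempty open subset of $S$ lies in a proper analytic subset of $A$.

\textit{Step 4.}
Suppose that $d>0$. By \eqref{eqn:ruling}, each point of $S$ lies on an affine complex line
whose intersection with $\D$ is contained in $E$.
Since $\Gamma\backslash E$ is algebraic, Theorem \ref{thm:AL} shows that this point lies in
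a proper weakly special subdomain of positive dimension, hence in a proper special subdomain.
There are only countably many of the latter, so by Baire's theorem one of them contains an open subset of $S$.
By Step 3 it contains $A$. Thus $A$ is special when $d>0$.

\textit{Step 5.}
If $A$ is special, Lemma \ref{lem:special} and the equality in \eqref{eqn:tangent} give (a) or (b).
If $A$ is not special, then $d=0$. By the same equality, the Gauss map of $A$ restricts on $S\simeq B'$
to the real Gauss map of $B'$, which is a local diffeomorphism to $\proj(V^{\vee})$.
So the Gauss map of $A$ has complex rank $n-1$ along $S$. Shrinking $A$ and $B'$, we obtain (c).
\end{proof}

\section{Growth of coefficients}\label{sec:main}

In \S\ref{ssec:Gauss} we prove the independence theorem for Gauss maps.
Theorems \ref{main} and \ref{thm:rigid} are deduced from it in \S\ref{ssec:Fourier},
and Corollary \ref{cor:product} in \S\ref{ssec:product}. Examples are given in \S\ref{ssec:example}.

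\subsection{Gauss maps}\label{ssec:Gauss}

Let $G_{1},\dots,G_{k}$ be $\Q$-groups acting on $\D$ as before.
For each $j$, let $A_{j}$ be a non-special branch of a modular hypersurface $E_{j}$ for $G_{j}$.
Assume that the Gauss maps send all $A_{j}$ biholomorphically onto
the same open set $\mathcal{U}\subset\proj(V_{\C}^{\vee})$.
Let $Z_{j}\colon\mathcal{U}\to V_{\C}$ be their inverses.
We call $Z_{j}$ and $Z_{l}$ \textit{homothetic} if $Z_{l}=g\circ Z_{j}$ for a map
\begin{equation*}
g(Z)=cZ+b,\qquad c>0,\quad b\in V,
\end{equation*}
which carries the $\Q$-structure $G_{j}$ to $G_{l}$. This is an equivalence relation.

\begin{proposition}\label{prop:Gauss}
If no two of $Z_{1},\dots,Z_{k}$ are homothetic, then their $kn$ coordinates are
algebraically independent over the field of rational functions on $\proj(V_{\C}^{\vee})$.
\end{proposition}

\begin{proof}
The group $L(\C)$ has a Zariski open orbit $\mathcal{O}$ in $\proj(V_{\C}^{\vee})$,
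because $L(\R)^{+}$ is transitive on the dual cone of $C$.
By the identity theorem we may shrink $\mathcal{U}$, so we assume $\mathcal{U}\subset\mathcal{O}$. Put
\begin{equation*}
\Sigma=\{(Z_{1}(\nu),\dots,Z_{k}(\nu))\mid\nu\in\mathcal{U}\}\subset\D^{k}.
\end{equation*}
This is a complex manifold of dimension $n-1$. We must show that the points
$(Z_{1}(\nu),\dots,Z_{k}(\nu),\nu)$ are Zariski dense in $V_{\C}^{k}\times\mathcal{O}$.

\textit{First suppose that $\Sigma$ lies in no proper weakly special subdomain.}
Let $P_{j}$ be the principal bundle of \S\ref{ssec:AS} for $G_{j}$, so that $P=\prod P_{j}$.
Let $p\in P_{j}$ lie over a smooth point of the algebraic hypersurface $\Gamma_{j}\backslash E_{j}$.
We lift the tangent space of this hypersurface to $p$ by the connection, and then apply $d\beta$.
The result is a hyperplane in $T_{\beta(p)}\check{\D}$.
This defines an algebraic, $G_{j}(\C)$-equivariant map $\tau_{j}$
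to the bundle of tangent hyperplanes of $\check{\D}$. Explicitly,
\begin{equation*}
\tau_{j}([Z,g])=g^{-1}\cdot(Z,\,T_{Z}E_{j}).
\end{equation*}
Over $V_{\C}$ the bundle of hyperplanes is $V_{\C}\times\proj(V_{\C}^{\vee})$.
Let $W_{j}=\tau_{j}^{-1}(V_{\C}\times\mathcal{O})$. It has dimension $n-1+\dim G_{j}$.
The map $W_{j}\to\mathcal{O}$ is $L(\C)$-equivariant and its target is homogeneous,
so all of its fibers have dimension $\dim G_{j}$. Hence the locally closed subvariety
\begin{equation*}
W=W_{1}\times_{\mathcal{O}}\cdots\times_{\mathcal{O}}W_{k}\ \subset\ P
\end{equation*}
has dimension $n-1+\dim\mathbf{G}$.

We have $\sigma(\Sigma)\subset W$. By Theorem \ref{thm:AS}, the Zariski closure $W^{\circ}$ of $\sigma(\Sigma)$ in $W$
has the same dimension as $W$. So it is an irreducible component of $W$.
Translations do not change the direction of a hyperplane, so $N(\C)^{k}$ acts on $W$.
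This group is connected, and therefore preserves $W^{\circ}$.
Thus the image of $W^{\circ}$ in $V_{\C}^{k}\times\mathcal{O}$ is invariant under all translations of $V_{\C}^{k}$.
Its projection to $\mathcal{O}$ contains $\mathcal{U}$.
Hence the image of $W^{\circ}$ is Zariski dense, and so is the image of $\sigma(\Sigma)$, as required.

When $k=1$ we are always in this case, because $A_{1}$ is not special.

\textit{Now suppose that $\Sigma$ lies in a proper weakly special subdomain $H(\R)^{+}z$.}
Its projection to the $j$-th factor is weakly special and contains $A_{j}$, so it equals $\D$.
Hence $H$ surjects onto each $G_{j}$.
The $G_{j}$ are $\Q$-simple and adjoint, and $H\ne\mathbf{G}$.
By Goursat's lemma, there are $j\ne l$ such that the image of $H$ in $G_{j}\times G_{l}$
is the graph of a $\Q$-isomorphism $\alpha$.
The circle of rotations about $z$ normalizes $H$, so $\alpha$ sends each rotation about $z_{j}$
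to the rotation about $z_{l}$ by the same angle.
Therefore $\gamma z_{j}\mapsto\alpha(\gamma)z_{l}$ is a holomorphic automorphism $g$ of $\D$.
It carries $G_{j}$ to $G_{l}$, and $Z_{l}=g\circ Z_{j}$.

Since $g$ maps $A_{j}$ to $A_{l}$, the covector $\nu\circ dg_{Z}$ is proportional to $\nu$ when $Z=Z_{j}(\nu)$.
Automorphisms of $\D$ are rational maps, so this is an algebraic condition on $(Z,\nu)$.
By the case $k=1$, it holds for all $Z$ and $\nu$.
So $dg_{Z}$ is a scalar for every $Z$. As $n\geq2$, this scalar is constant, and $g(Z)=cZ+b$.
From $g(\D)=\D$ we get $c>0$ and $b\in V$.
Thus $Z_{j}$ and $Z_{l}$ are homothetic, contrary to our hypothesis.
\end{proof}

\subsection{Fourier coefficients}\label{ssec:Fourier}

Suppose that we are in case (c) of Proposition \ref{prop:boundary}.
Then $A^{\ast}$ is a non-special branch of $E^{\ast}$, and the inverse of its Gauss map is
$Z^{\ast}(\nu)=-\overline{Z(\bar{\nu})}$.
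We restrict $Z$ and $Z^{\ast}$ to a common neighborhood of a real point.
By Equation \eqref{eqn:gradient}, on the corresponding open cone of inner normals we have
\begin{equation}\label{eqn:double}
\nabla h=\im Z=\im Z^{\ast},\qquad 2i\,\nabla h=Z+Z^{\ast}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
We only use that $F$ is singular along $E$ in the sense of \S\ref{ssec:growth}.
We have seen that $\Xi$ is open and that $h$ is analytic on it.
Apply Proposition \ref{prop:boundary} to the open set of Lemma \ref{lem:origin}.
Case (a) is impossible there, since it gives $(\xi,Y)=0$.
In cases (b) and (c) the Gauss curvature is nonzero.
This produces a nonempty open cone of visible directions, on which $h>0$ by Equation \eqref{eqn:gradient}.

Let $\Xi_{0}$ be a connected component of $\Xi$, and apply Proposition \ref{prop:boundary} to
the open subset $Y(\Xi_{0})$ of $B$. Again (a) is impossible.
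In case (b), the convex set $\Omega$ lies on the side $Q>m$.
So the inner normals at $Y$ are $\xi=\frac{t}{2}dQ_{Y}$ with $t>0$.
For these we have $h(\xi)=tm$ and $Q^{\vee}(\xi)=t^{2}m$.
Thus (1) holds on an open subset of $\Xi_{0}$.

Consider case (c). If $Z$ and $Z^{\ast}$ are not homothetic,
Proposition \ref{prop:Gauss} with $k=2$ shows that the coordinates of $Z+Z^{\ast}$ are algebraically independent.
If $Z^{\ast}=cZ+b$ with $c>0$, then $Z+Z^{\ast}=(1+c)Z+b$,
and the same conclusion follows from Proposition \ref{prop:Gauss} with $k=1$.
These functions are homogeneous of degree $0$, so they remain independent over $\C(\xi_{1},\dots,\xi_{n})$.
A polynomial relation which holds for real $\xi$ also holds for complex $\xi$.
By Equation \eqref{eqn:double}, (2) holds on an open subset of $\Xi_{0}$.

Both conclusions extend to $\Xi_{0}$ by analytic continuation, and they exclude each other.
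Finally, if $E$ consists of rational quadratic divisors, it has no non-special branch, so (c) does not occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Apply Proposition \ref{prop:boundary} to $F_{1}$ and then to $F_{2}$, shrinking the given cone each time.
Both times we are in case (c).
We obtain maps $Z_{1},Z_{1}^{\ast},Z_{2},Z_{2}^{\ast}$ on a common open set,
and Equation \eqref{eqn:double} gives
\begin{equation*}
Z_{1}+Z_{1}^{\ast}=Z_{2}+Z_{2}^{\ast}.
\end{equation*}
Express the four maps in terms of representatives of their homothety classes.
By Proposition \ref{prop:Gauss}, the representatives satisfy no nontrivial affine relation.
The representative of $Z_{1}$ occurs on the left with a positive coefficient, so it also occurs on the right.
Hence one of $Z_{2},Z_{2}^{\ast}$ equals $cZ_{1}+b$, where $Z\mapsto cZ+b$ carries $G_{1}$ to $G_{2}$.
Taking imaginary parts and using Equation \eqref{eqn:double}, we find that $c=1$.

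A translation acts trivially on $N$ by conjugation.
So $G_{1}$ and $G_{2}$ define the same $V_{\Q}$, and $G_{1}=G_{2}$ by \S\ref{ssec:tube}.
Translation by $b$ changes the Euler vector field by the constant field $\pm b$, so $b\in V_{\Q}$.
Finally, $A_{2}$ or $A_{2}^{\ast}$ equals $A_{1}+b$, which gives the common polar component.
\end{proof}

A single expansion sees only the poles lying over $B$. The other poles are detected by multiples of $F$.

\begin{corollary}\label{cor:all poles}
All poles of $F$ are rational quadratic divisors if and only if case {\rm (2)} occurs for
no Fourier expansion of $\Phi F$, where $\Phi$ ranges over the nonzero holomorphic modular forms.
\end{corollary}

\begin{proof}
The ``only if'' part is the last assertion of Theorem \ref{main}.
Conversely, suppose that a component $E_{0}$ of $\Gamma\backslash E$ does not come from a rational quadratic divisor.
Modular forms embed the Baily--Borel compactification in a projective space.
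So there is a holomorphic form $\Phi$ which cancels all the other poles of $F$ and does not vanish on $E_{0}$.
The form $\Phi F$ has a Fourier expansion by Remark \ref{rmk:existence} below,
and case (1) is impossible for it.
\end{proof}

\subsection{Product expansions}\label{ssec:product}

By a \textit{product expansion} of $F$ we mean an identity
\begin{equation*}
F=\kappa\,q^{\rho}\prod_{\lambda\ne0}(1-q^{\lambda})^{c(\lambda)},\qquad\kappa\in\C^{\times},\quad c(\lambda)\in\C,
\end{equation*}
on the tube over an open ball in $C$, on which $\sum|c(\lambda)q^{\lambda}|<\infty$,
and $|q^{\lambda}|<1$ whenever $c(\lambda)\ne0$.
The Fourier coefficients $a(\lambda)$ of $\varphi=\log(F/\kappa q^{\rho})$ are related to the exponents by
\begin{equation}\label{eqn:Mobius}
a(\lambda)=-\sum_{d\mid\lambda}\frac{c(\lambda/d)}{d},\qquad
c(\lambda)=-\sum_{d\mid\lambda}\frac{\mu(d)\,a(\lambda/d)}{d}.
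\end{equation}

\begin{remark}\label{rmk:existence}
Every nonzero meromorphic modular form has a product expansion, and in particular a Fourier expansion.
Indeed, it is a quotient of two holomorphic forms, which we treat with the same general $Y\in C$.
The Fourier support of a holomorphic form lies in the closed dual cone,
so $(\lambda,Y)$ has a unique minimum on it, say at $\rho$.
Over a ball around $tY$ with $t$ large, the term $q^{\rho}$ dominates the sum of
the absolute values of all other terms.
We can then expand the logarithm and define $c(\lambda)$ by Equation \eqref{eqn:Mobius}.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:product}]
Let $E$ be the support of ${\rm div}(F)$. It is nonempty by the Koecher principle.
Let $\Omega$ be the component of $C\setminus\im(E)$ containing the given ball.
The tube $V+i\Omega$ is convex and $F$ is invertible on it,
so $\varphi$ extends to a periodic holomorphic function there.
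It is singular along $E$, since $F=\kappa q^{\rho}e^{\varphi}$.
Hence the proof of Theorem \ref{main} applies to the growth function $h$ of $a(\lambda)$.

It remains to show that $\max(h,0)=\max(h_{c},0)$.
Let $|\xi|=1$ and $s>\max(h(\xi),0)$.
Then $a(\lambda)=O(e^{2\pi s|\lambda|})$ on an open cone containing $\xi$.
The sums in Equation \eqref{eqn:Mobius} have $O(|\lambda|)$ terms, all on the ray of $\lambda$.
Hence $c(\lambda)=O(|\lambda|e^{2\pi s|\lambda|})$ on the same cone, and $h_{c}(\xi)\leq s$.
The opposite inequality is proved in the same way.

For the last assertion, note that the derivatives of an analytic semialgebraic function are algebraic.
This excludes case (2).
\end{proof}

\subsection{Examples}\label{ssec:example}

We close with examples of both cases.

\begin{example}
The exponent at $(\xi_{1},\xi_{2})$ in the product expansion of $j(\tau_{1})-j(\tau_{2})$
is the coefficient of $q^{\xi_{1}\xi_{2}}$ in $j-744$.
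So $h_{c}=2\sqrt{\xi_{1}\xi_{2}}$ on the positive quadrant.
Here $Q=y_{1}y_{2}$ and $Q^{\vee}=4\xi_{1}\xi_{2}$.
This is case (1) with $m=1$, and the corresponding divisor is $\tau_{1}\tau_{2}=-1$.
\end{example}

\begin{example}
For ${\rm Sp}_{4}(\Z)$ we have $Q=\det$ and $Q^{\vee}(T)=4\det T$.
Igusa's cusp form $\chi_{10}$ is a Borcherds product, so only case (1) occurs for $1/\chi_{10}$.
The known entropy $2\pi\sqrt{\det T}$ (see \cite{BCGK}) corresponds to $m=1/4$.

On the other hand, let $E_{k}$ be the Siegel Eisenstein series of even weight $k\geq4$.
It tends to $1$ at the $0$-dimensional cusp, which lies in the closure of every Humbert surface.
So $E_{k}$ vanishes on no Humbert surface, and only case (2) occurs for $1/E_{k}$.
This contrasts with degree $1$, where the coefficients of $1/E_{4}$ and $1/E_{6}$
grow like $e^{\pi\sqrt{3}\lambda}$ and $e^{2\pi\lambda}$ (\cite{HR}).
\end{example}

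\begin{example}
Suppose that $\D$ has rank at least $3$. This includes Siegel and Hermitian modular forms of degree at least $3$,
Hilbert modular forms over fields of degree at least $3$, and modular forms on the exceptional tube domain.
Then only case (2) occurs, both for the Fourier coefficients of any form with poles
and for the product exponents of any nonconstant form.
For instance, this applies to the product of the even theta constants in degree $3$,
to the Schottky form in degree $4$, and to their reciprocals.
\end{example}

\end{document}
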